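\documentclass[reqno,oneside,12pt]{amsart}
\usepackage{fullpage}
\usepackage{setspace}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rb}{\mathbf{b}}
\newcommand{\rc}{\mathbf{c}}
\newcommand{\rs}{\mathbf{s}}
\newcommand{\rx}{\mathbf{x}}

\begin{document}

\setstretch{1.2}

\title{On the constant in Pl\"unnecke's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pl\"unnecke's inequality, which dates from 1970, asserts that if finite sets $A,B$ in an abelian group satisfy $|A+B|\le K|A|$, then the $h$-fold sumset $hB$ has at most $K^h|A|$ elements.

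For every $h\ge 2$ we find the optimal constant in this inequality as $K\to\infty$, by proving that
$$|hB|\le (1+o(1))\frac{K^h}{h!}|A|.$$
For $h\ge3$ the constant is optimal even when $A=B$. For fixed $h$ and large $K$, this solves Tao's problem on the growth of iterated sumsets asymptotically in the class of abelian groups, and to within a factor of $e$ in the integers.
\end{abstract}
\maketitle

\section{Introduction}

Much of additive combinatorics rests on the principle that one small sumset forces many others to be small. For finite, non-empty subsets $A,B$ of an abelian group, write
\[ A+B=\{a+b: a\in A,\ b\in B\}\qquad\text{and}\qquad hB=\{b_1+\dots+b_h: b_1,\dots,b_h\in B\}. \]
The basic form of the principle is \emph{Pl\"unnecke's inequality} \cite{Plunnecke,Ruzsa89}, according to which
\begin{equation}\label{eq:plunnecke}
|A+B|\le K|A|\quad\Longrightarrow\quad |hB|\le K^h|A|.
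\end{equation}
We refer to Ruzsa's notes \cite{RuzsaNotes} for its history and applications, and to Petridis \cite{Petridis12} for a short proof.

The exponent of $K$ in \eqref{eq:plunnecke} cannot be lowered. For $h\ge3$ this remains so when $A=B$, as one sees from Ruzsa's example of a cube with long segments attached along the axes \cite{RuzsaNotes}. Moreover, Petridis \cite{Petridis11} showed that the inequality for commutative graphs from which \eqref{eq:plunnecke} was first derived is sharp. It is a different question how close actual sumsets can come to \eqref{eq:plunnecke}. For an abelian group $G$, let
\[ f_G(h,K)=\sup\bigl\{|hA|/|A| \;:\; A\subseteq G \text{ finite and non-empty},\ |A+A|\le K|A|\bigr\}. \]
In 2004, Tao posed the problem of determining this function for $G=\Z$, see \cite[Problem 4.8]{CrootLev}. Han and Zhong \cite{HanZhong} recently did so when $K$ is fixed and $h$ is sufficiently large. Our subject is the opposite range, in which $h$ is fixed and $K$ is large.

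Gains depending on $h$ are known for some neighbouring inequalities. Petridis \cite{Petridis13} obtained one in Ruzsa's bound for $|A+hB|$, and Eliahou and Mazumdar \cite{EM} used Macaulay's theorem to sharpen the comparison between $|hB|$ and $|(h-1)B|$, see also Hegde \cite{Hegde}. These results do not lower the constant in \eqref{eq:plunnecke}. Let $C_h$ be the least constant for which
\[ |A+B|\le K|A|\quad\Longrightarrow\quad |hB|\le (C_h+o(1))K^h|A| \qquad (K\to\infty). \]
To our knowledge, the best available bounds were
\[ 1/h!\le C_h\le 1, \]
where the lower bound comes from taking $A$ to be a single point and $B$ to be a set of $K$ linearly independent vectors.

We show that the lower bound is the truth for every $h$.

\begin{theorem}\label{thm:main}
Let $h\ge2$, and let $A,B$ be finite, non-empty subsets of an abelian group with $|A+B|\le K|A|$. Then
\begin{equation}\label{eq:main}
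|hB|\le \bigl(1+O_h(K^{-1/(h2^h)})\bigr)\frac{K^h}{h!}|A|.
\end{equation}
In particular, $C_h=1/h!$.
\end{theorem}

The known proofs of \eqref{eq:plunnecke} produce a non-empty set $X\subseteq A$ with $|X+hB|\le K^h|X|$, and it is worth noting that in this stronger statement the constant $1$ \emph{cannot} be improved. Indeed, let $B$ be the standard basis of $\Z^n$ and let $A=jB$, so that $K=(n+j)/(j+1)$. One step of P\'olya's urn carries the uniform measure on $iB$ to the uniform measure on $(i+1)B$. Hence every non-empty $X\subseteq A$ satisfies
\begin{equation}\label{eq:simplex}
\frac{|X+hB|}{|X|}\ge\frac{|(j+h)B|}{|jB|}=\prod_{i=0}^{h-1}\frac{n+j+i}{j+1+i}\ge\Bigl(\frac{j+1}{j+h}\Bigr)^hK^h,
\end{equation}
and both $j$ and $K$ may be as large as we like. Any proof of Theorem~\ref{thm:main} must therefore distinguish $hB$ from $X+hB$.

For $h\ge3$, the constant $1/h!$ is needed even when $A=B$. We give two examples, each consisting of a large structured part together with a negligible part that raises the dimension. Ruzsa's example has this shape, and so do the extremal sets of Lim, Mudgal, Pohoata and Shao \cite{LMPS}. Let $E=\{e_1,\dots,e_m\}$ be the standard basis of $\F_q^m$ or of $\Z^m$, let intervals consist of integers, and consider
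\begin{align}
A&=(V^3\times\{0\})\cup(S\times E) &&\subseteq V^3\times\F_q^m, \label{eq:ex1}\\
A&=([0,(h-1)N]\times\{0\})\cup(S'\times E) &&\subseteq \Z\times\Z^m. \label{eq:ex2}
\end{align}
In Example~\eqref{eq:ex1}, $V$ is a vector space over $\F_q$ with $g$ elements, and $S$ is the union of the three coordinate copies of $V$ in $V^3$. Thus $|S|\le3g$ and $hS=V^3$, which gives
\[ |A|=g^3+O_m(g),\qquad |A+A|=(m+1)g^3+O_m(g^2),\qquad |hA|\ge\binom mh g^3. \]
In Example~\eqref{eq:ex2}, we put $N=g^3$ and $S_j=\{0,g^j,\dots,(g-1)g^j\}$, and we let $S'$ be the union of the six sets $S_j$ and $N-S_j$ with $j\in\{0,1,2\}$. The intervals
\begin{align*}
S_0+S_1+S_2&=[0,N-1],\\
(N-S_0)+S_1+S_2&=[N-g+1,2N-g],\\
(N-S_0)+(N-S_1)+S_2&=[2N-g^2+1,3N-g^2],\\
(N-S_0)+(N-S_1)+(N-S_2)&=[2N+1,3N]
\end{align*}
cover $[0,3N]$, and $\{0,N\}\subseteq S'\subseteq[0,N]$. So $hS'=[0,hN]$ while $|S'|\le 6g$, and as $g\to\infty$ we obtain
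\[ \frac{|A+A|}{|A|}\to 2+\frac{mh}{h-1},\qquad \frac{|hA|}{|A|}\ge\frac{h}{h-1}\binom mh-o(1). \]
A homomorphism to $\Z$ which is injective on $A\cup 2A\cup hA$ transfers this example to the integers.

Choosing $m=\lfloor K\rfloor-2$ in the first example and $m=\lfloor(1-1/h)(K-3)\rfloor$ in the second, and applying Theorem~\ref{thm:main} with $B=A$, we arrive at the following.

\begin{corollary}\label{cor:tao}
Fix $h\ge3$ and let $K\to\infty$. Then $f_G(h,K)\le(1+o(1))K^h/h!$ uniformly over all abelian groups $G$, with asymptotic equality whenever $G$ is an infinite vector space over a finite field. In the integers,
\[ \Bigl(1-\frac1h\Bigr)^{h-1}-o(1)\;\le\; \frac{f_\Z(h,K)}{K^h/h!}\;\le\;1+o(1). \]
\end{corollary}

The two bounds for $f_\Z$ differ by a factor smaller than $e$. We have not been able to close this last gap.

Pl\"unnecke's own motivation was the theory of essential components. Write $\N_0$ for the non-negative integers and $\sigma(A)=\inf_{n\ge1}|A\cap[1,n]|/n$ for the Schnirelmann density of a set $A\subseteq\N_0$. He proved in \cite{Plunnecke} that $\sigma(A+B)\ge\sigma(A)^{1-1/h}$ whenever $hB=\N_0$. Theorem~\ref{thm:main} shows that, for sparse sets $A$, the best constant in this estimate grows linearly with $h$.

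\begin{corollary}\label{cor:density}
Fix $h\ge2$, and let $A,B\subseteq\N_0$ satisfy $hB=\N_0$ and $\sigma(A)=\alpha>0$. Then, as $\alpha\to0$,
\[ \sigma(A+B)\ge(\gamma_h-o(1))\,\alpha^{1-1/h},\qquad\text{where}\quad \gamma_h=\bigl((h-1)!\,(1-1/h)^{h-1}\bigr)^{1/h}. \]
Here $\gamma_h$ cannot be replaced by any constant larger than $h$.
\end{corollary}

Note that $\gamma_h>1$ for $h\ge4$, and that $\gamma_h\sim h/e$ as $h\to\infty$.

\medskip

{\bf Proof ideas.} We adapt the scheme by which Lim, Mudgal, Pohoata and Shao \cite{LMPS} found the sharp doubling constant of sets containing a cube. They pass to down-sets, cut a set and its sumset into matching blocks, and compare the two block by block, so that only a numerical inequality for the block sizes remains. Their coordinate compressions can shrink $hB$, which is the wrong direction for an upper bound. We use instead a compression in the spirit of Macaulay \cite{Macaulay}, which preserves the sizes of all the relevant sumsets, and we do not need the Brunn--Minkowski inequality.

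Given sets $U$ and $R$, the compression splits $U+R$ and $U+hR$ into blocks indexed by the points $x\in U$, in such a way that the two blocks belonging to $x$ are layers of a single down-set. If the block in $U+R$ has $N_x$ elements, then the block in $U+hR$ has at most $\binom{N_x+h-1}{h}$ elements, and this is the source of the factor $1/h!$. If $|U+R|\le K|U|$, then the numbers $N_x$ are at most $K$ on average, and it remains to make them nearly equal.

By \eqref{eq:simplex}, this is not always possible. What rescues us is that a large sumset $hB$ gives rise to a probability measure on $B$ which assigns little mass to every translate of Pl\"unnecke's set $X$. We use this measure to choose the compression at random. For a probability measure $p$ with finite support $P$ and a real number $t>0$, let $R_t$ denote the random subset of $P$ which contains each $b\in P$ independently with probability $1-e^{-tp(b)}$.

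\begin{theorem}\label{thm:random}
Let $h\ge2$ and $K,T\ge1$. Let $X$ be a finite, non-empty subset of an abelian group $G$, and let $p$ be a probability measure on $G$ with finite support $P$. Suppose that
\[ |X+P|\le K|X|\qquad\text{and}\qquad p(z+X)\le\delta\quad\text{for all } z\in G. \]
Then there is a non-empty set $U\subseteq X$ such that $\E|U+R_T|\le K|U|$ and
\[ \E|U+hR_T|\le\Bigl(\frac{K^h}{h!}+O_h\bigl(K^{h-1}+T^{h+1}\delta^2\bigr)\Bigr)|U|. \]
\end{theorem}

We will have $\delta=h!/K$, so Theorem~\ref{thm:random} is useful only when $T$ is not much larger than $K$. The set $R_T$ may then be a minute part of $B$. An exchange argument shows that $U+hR_T$ nevertheless covers almost all of a translate of $hB$.

\medskip

{\bf Organization of the paper.} In \S2 we carry out the exchange argument and deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:random}. The compression and the block decomposition are set up in \S3, and \S4 contains the proof of Theorem~\ref{thm:random}. Corollary~\ref{cor:density} is proved in \S5, and \S6 lists some questions that we leave open.

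\section{Sampling and exchanges}

Let $A,B\subseteq G$ be as in Theorem~\ref{thm:main}. The only external result that we need is Petridis's form of Pl\"unnecke's inequality \cite{Petridis12}.

\begin{fact}\label{fact:petridis}
If $|A+B|\le K|A|$, then there is a non-empty set $X\subseteq A$ such that $|X+jB|\le K^j|X|$ for all $j\ge1$.
\end{fact}

Fix such a set $X$. In view of \eqref{eq:plunnecke}, we may take $K$ to be large in terms of $h$. We may also suppose that
\begin{equation}\label{eq:large}
|hB|\ge \frac{K^h}{h!}|A|,
\end{equation}
since otherwise there is nothing to prove.

\subsection*{A spread measure}

For each $s\in hB$, fix one way of writing $s$ as a sum of $h$ elements of $B$. Let $\rs$ be a uniformly random element of $hB$, and let $\rb_1,\dots,\rb_h$ be its summands, listed in a uniformly random order. These random variables may be highly dependent, but they all have the same law. We call this law $p$ and its support $P\subseteq B$, and we set $\delta=h!/K$.

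\begin{lemma}[Spread]\label{lem:spread}
For every $z\in G$, we have $p(z+X)\le\delta$.
\end{lemma}

\begin{proof}
If $\rb_1\in z+X$, then $\rs\in z+X+(h-1)B$. By Fact~\ref{fact:petridis} and \eqref{eq:large}, the latter event has probability at most $K^{h-1}|X|/|hB|\le h!/K$.
\end{proof}

\subsection*{Exchanging one summand}

The next lemma says that a typical sum $x+b$ can be rewritten so that its second summand lies in a small random set.

\begin{lemma}\label{lem:onestep}
Let $U\subseteq X$ be non-empty, and suppose that $\E|U+R_t|\le K|U|$. Then
\[ \frac1{|U|}\sum_{x\in U}\sum_{b\in P}p(b)\,\PP(x+b\notin U+R_t)\le\frac Kt. \]
\end{lemma}

\begin{proof}
Put $r(y)=p(y-U)$, so that $\PP(y\notin U+R_t)=e^{-tr(y)}$. Grouping the terms according to the value of $y=x+b$ and using $ue^{-u}\le1-e^{-u}$, we find that the left-hand side equals
\[ \frac1{|U|}\sum_y r(y)e^{-tr(y)}\le\frac1{t|U|}\sum_y\bigl(1-e^{-tr(y)}\bigr)=\frac{\E|U+R_t|}{t|U|}\le\frac Kt. \qedhere \]
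\end{proof}

\subsection*{Exchanging all summands}

We now apply Lemma~\ref{lem:onestep} to $\rb_1,\dots,\rb_h$ in turn. Each exchange moves the base point in $U$, and the new base point need not be independent of the remaining summands. Lemma~\ref{lem:spread} limits this dependence, and we compensate for it by taking a larger sample at each step. Set
\[ M=K^{1/(h2^h)},\qquad t_i=KM^{2^{i-1}}\quad(1\le i\le h),\qquad T=t_1+\dots+t_h. \]

\begin{lemma}[Exchange]\label{lem:exchange}
Let $U\subseteq X$ be non-empty, and suppose that $\E|U+R_T|\le K|U|$. Then
\[ \E|U+hR_T|\ge\Bigl(1-\frac{h\,(h!)^{h-1}}{M}\Bigr)|hB|. \]
\end{lemma}

\begin{proof}
Let $R^{(i)}$ be distributed as $R_{t_i}$ for $1\le i\le h$, and let $\rx_0$ be uniform on $U$. We take $R^{(1)},\dots,R^{(h)}$, the point $\rx_0$ and the tuple $\rb=(\rb_1,\dots,\rb_h)$ to be mutually independent. The union $R=R^{(1)}\cup\dots\cup R^{(h)}$ is then distributed as $R_T$.

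Run the following process for $i=1,\dots,h$. If $\rx_{i-1}+\rb_i\notin U+R^{(i)}$, the process \emph{fails at step $i$} and stops. Otherwise, use a fixed rule to choose a decomposition
\[ \rx_{i-1}+\rb_i=\rx_i+\rc_i,\qquad \rx_i\in U,\quad \rc_i\in R^{(i)}. \]
Below, the event $\rx_i=x$ includes the requirement that $\rx_i$ is defined.

Put $\Delta_i=\prod_{j=1}^i(\delta t_j)=(h!)^iM^{2^i-1}$. We claim that
\begin{equation}\label{eq:density}
\PP(\rx_i=x\mid\rb=\beta)\le\frac{\Delta_i}{|U|}
\end{equation}
for all $0\le i\le h$, all $x\in U$ and all possible values $\beta=(\beta_1,\dots,\beta_h)$ of $\rb$. This is clear for $i=0$. For $i\ge1$, if $\rx_{i-1}=x'$ and $\rx_i=x$, then $x'+\beta_i-x\in R^{(i)}$. The set $R^{(i)}$ is independent of $(\rb,\rx_{i-1})$, and it contains a given element $c$ with probability at most $t_ip(c)$. By induction and Lemma~\ref{lem:spread},
\[ \PP(\rx_i=x\mid\rb=\beta)\le\frac{\Delta_{i-1}}{|U|}\sum_{x'\in U}t_i\,p(x'+\beta_i-x)\le\frac{\Delta_{i-1}t_i\delta}{|U|}=\frac{\Delta_i}{|U|}, \]
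which proves \eqref{eq:density}.

Since $t_i\le T$, we have $\E|U+R_{t_i}|\le K|U|$. Using the independence of $R^{(i)}$ once more, together with \eqref{eq:density} and Lemma~\ref{lem:onestep}, we see that the process fails at step $i$ with probability at most
\[ \frac{\Delta_{i-1}}{|U|}\sum_{x\in U}\sum_{b\in P}p(b)\,\PP\bigl(x+b\notin U+R^{(i)}\bigr)\le\frac{\Delta_{i-1}K}{t_i}=\frac{(h!)^{i-1}}{M}. \]
If the process never fails, then
\[ \rx_0+\rs=\rx_h+\rc_1+\dots+\rc_h\in U+hR. \]
On the other hand, conditionally on $\rx_0$ and $R$, the point $\rx_0+\rs$ is uniform on a set of size $|hB|$. Therefore
\[ 1-\frac{h\,(h!)^{h-1}}M\le\PP(\rx_0+\rs\in U+hR)\le\frac{\E|U+hR|}{|hB|}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:random}]
Fact~\ref{fact:petridis} and Lemma~\ref{lem:spread} show that $X$ and $p$ satisfy the hypotheses of Theorem~\ref{thm:random}. Let $U$ be the set that it provides for our value of $T$. Since $T\le hKM^{2^{h-1}}$ and $(h+1)2^{h-1}+1\le h2^h$, we have
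\[ K^{h-1}+T^{h+1}\delta^2=O_h\bigl(K^{h-1}M^{(h+1)2^{h-1}}\bigr)=O_h(K^h/M). \]
Lemma~\ref{lem:exchange} now gives
\[ \bigl(1-O_h(1/M)\bigr)|hB|\le\E|U+hR_T|\le\bigl(1+O_h(1/M)\bigr)\frac{K^h}{h!}|U|. \]
As $|U|\le|A|$ and $M$ is large in terms of $h$, inequality \eqref{eq:main} follows.
\end{proof}

\section{Compressions and blocks}

This section involves no randomness. Let $U,R\subseteq G$ be finite sets, and suppose that we are given real numbers $a_x$ for $x\in U$ and $\tau_b$ for $b\in R$. We order $\N_0^R$ coordinatewise, and we call $D\subseteq\N_0^R$ a \emph{down-set} if $v\in D$ and $0\preceq u\preceq v$ imply $u\in D$.

A \emph{representation} is a pair $(x,v)\in U\times\N_0^R$. Its \emph{value}, \emph{degree} and \emph{cost} are, respectively,
\[ x+\sum_{b\in R}v_b\,b,\qquad |v|=\sum_{b\in R}v_b,\qquad a_x+\sum_{b\in R}v_b\tau_b. \]
We order the representations by increasing cost. Ties are broken first by a fixed ordering of $U$, and then by a fixed lexicographic ordering of $\N_0^R$. The result is a total order which is preserved when the same vector is added to the second entries of two representations.

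\begin{definition}[Compression]
A representation is \emph{minimal} if it comes first among all representations with the same value and the same degree. The \emph{compression} of $(U,R)$ is the family of sets
\[ D_x=\{v\in\N_0^R:(x,v)\text{ is minimal}\},\qquad x\in U. \]
We write $N_x$ for the number of vectors of degree $1$ in $D_x$.
\end{definition}

The use of minimal representations goes back to Macaulay \cite{Macaulay}, and it was applied to sumsets by Nathanson and Ruzsa \cite{NR}. What matters for us is the freedom to choose the costs.

\begin{lemma}[Block decomposition]\label{lem:blocks}
Each $D_x$ is a down-set, and
\[ |U+R|=\sum_{x\in U}N_x,\qquad |U+hR|\le\sum_{x\in U}\binom{N_x+h-1}{h}. \]
\end{lemma}

\begin{proof}
Suppose that $u\preceq v$ and $u\notin D_x$. Then some $(x',u')$ precedes $(x,u)$ and has the same value and degree. It follows that $(x',u'+v-u)$ precedes $(x,v)$ and has the same value and degree, so $v\notin D_x$. Thus $D_x$ is a down-set.

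Every element of $U+jR$ has exactly one minimal representation of degree $j$, and so
\[ |U+jR|=\sum_{x\in U}|\{v\in D_x:|v|=j\}|. \]
The case $j=1$ is the first formula. Since $D_x$ is a down-set, each of its vectors is supported on the $N_x$ coordinates whose unit vectors lie in $D_x$. There are $\binom{N_x+h-1}{h}$ vectors of degree $h$ supported on these coordinates, which gives the second formula.
\end{proof}

\section{Proof of Theorem \ref{thm:random}}

Let $X,p,P,K,T,\delta$ be as in Theorem~\ref{thm:random}. For $b\in P$, let $\tau_b$ be independent exponential random variables with $\PP(\tau_b>t)=e^{-tp(b)}$. We realise the random set in the theorem as
\[ R=R_T=\{b\in P:\tau_b\le T\}. \]
Put $F(W)=\E|W+R|$ for $W\subseteq X$. As in the proofs of Pl\"unnecke and Petridis, we take $U$ to be a non-empty subset of $X$ which minimises the ratio $F(U)/|U|$. Denoting the minimum by $\kappa$, we have $\kappa\le|X+P|/|X|\le K$, and
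\begin{equation}\label{eq:minimal}
F(U)=\kappa|U|,\qquad F(W)\ge\kappa|W|\quad\text{for all }W\subseteq U.
\end{equation}
In particular, $U$ satisfies the first conclusion of the theorem.

Given a deterministic vector $a\in\R^U$, we compress $(U,R)$ using the costs $a_x$ and $\tau_b$. The block sizes $N_x$ are now random variables. We write a representation of degree $1$ as $(x,b)$ with $b\in R$. Two distinct such representations with the same value involve different elements of $R$, so almost surely they have different costs.

We first choose $a$ so as to control the means of all the $N_x$ at once. The variational argument is the one familiar from semi-discrete optimal transport \cite{AHA}.

\begin{lemma}[Balancing]\label{lem:balance}
There is a vector $a\in\R^U$ such that $\E N_x\le K+1$ for every $x\in U$.
\end{lemma}

\begin{proof}
Define
\[ \Psi(a)=\E\sum_{y\in U+R}\min\{a_x+\tau_b: x\in U,\ b\in R,\ x+b=y\}-\kappa\sum_{x\in U}a_x. \]
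The sum inside the expectation is a Lipschitz function of $a$, with a constant that does not depend on the $\tau_b$. For each fixed $a$, almost surely every minimum is attained only once, and then the partial derivative of this sum with respect to $a_x$ is $N_x$. So $\Psi$ is continuous and, by dominated convergence,
\begin{equation}\label{eq:derivative}
\frac{\partial\Psi}{\partial a_x}=\E N_x-\kappa.
\end{equation}

We claim that $\Psi$ is bounded above. By \eqref{eq:minimal}, adding the same constant to all coordinates of $a$ does not change $\Psi(a)$, so we may assume that $a_x\le0$ for all $x$. Let $U_r=\{x\in U:a_x<-r\}$. Since $\tau_b\le T$ for $b\in R$, the sum inside the expectation is at most
\[ T|U+R|+\sum_{y\in U+R}\ \min_{x\in U\cap(y-R)}a_x=T|U+R|-\int_0^\infty|U_r+R|\,dr. \]
Moreover, $-\sum_xa_x=\int_0^\infty|U_r|\,dr$. Hence \eqref{eq:minimal} gives
\[ \Psi(a)\le T\kappa|U|-\int_0^\infty\bigl(F(U_r)-\kappa|U_r|\bigr)\,dr\le T\kappa|U|, \]
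as claimed.

It follows that the function $\Psi(a)-\sum_x|a_x|$ attains its maximum at some point $a$. At this point, increasing a coordinate $a_x$ by $\varepsilon>0$ increases $\Psi$ by at most $\varepsilon$. By \eqref{eq:derivative}, we get $\E N_x\le\kappa+1\le K+1$.
\end{proof}

From now on, $a$ is the vector given by Lemma~\ref{lem:balance}. The next lemma is the only point of this section where the hypothesis on $\delta$ is used. It shows that the factorial moments of $N_x$ are not much larger than those of a Poisson variable with the same mean.

\begin{lemma}[Moments]\label{lem:moments}
For every $x\in U$ and every integer $r\ge1$, we have
\[ \E\bigl[N_x(N_x-1)\cdots(N_x-r+1)\bigr]\le(\E N_x)^r+\binom r2T^{r+1}\delta^2. \]
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of pairs $(b,u)$ with $b\in P$ and $u$ a real number satisfying $0\le u\le T$. Let $\mu$ be the product of $p$ and Lebesgue measure on $\Omega$, so that $\mu(\Omega)=T$. For $\omega=(b,u)\in\Omega$, define a function $\ell_\omega$ on $P$ by
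\[ \ell_\omega(c)=\begin{cases}\min\bigl(T,\max(0,\,u+a_x-a_{x+b-c})\bigr)&\text{if }x+b-c\in U,\\ 0&\text{otherwise.}\end{cases} \]
Note that $\ell_\omega(b)=u$. For a non-negative function $\ell$ on $P$, we write $\|\ell\|=\sum_{c\in P}p(c)\ell(c)$.

Suppose that $b\in R$, and let $c\in P\setminus\{b\}$ be such that $x'=x+b-c\in U$. Ignoring ties, the pair $(x',c)$ is a representation preceding $(x,b)$ precisely when $\tau_c\le T$ and $a_{x'}+\tau_c<a_x+\tau_b$. Thus, up to an event of probability zero, $(x,b)$ is a minimal representation if and only if
\begin{equation}\label{eq:win}
\tau_b\le T\qquad\text{and}\qquad\tau_c\ge\ell_{(b,\tau_b)}(c)\quad\text{for all }c\in P.
\end{equation}
The density of $\tau_b$ at $u$ is $p(b)e^{-p(b)u}$. Conditioning on $\tau_b$ and summing over $b$, we obtain
\begin{equation}\label{eq:first}
\E N_x=\int_\Omega e^{-\|\ell_\omega\|}\,d\mu(\omega).
\end{equation}

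Now take distinct $b_1,\dots,b_r\in P$ and condition on $\tau_{b_i}=u_i\le T$ for $1\le i\le r$. Write $\omega_i=(b_i,u_i)$ and $\ell=\max_i\ell_{\omega_i}$. For \eqref{eq:win} to hold for each of $b_1,\dots,b_r$, we need $u_i=\ell(b_i)$ for every $i$, and $\tau_c\ge\ell(c)$ for all other $c\in P$. When the first requirement is met, the joint density of $\tau_{b_1},\dots,\tau_{b_r}$ multiplied by the probability of the second requirement equals $p(b_1)\cdots p(b_r)e^{-\|\ell\|}$. Integrating over the $u_i$ and summing over the $b_i$, we deduce that
\begin{equation}\label{eq:rth}
\E\bigl[N_x(N_x-1)\cdots(N_x-r+1)\bigr]\le\int_{\Omega^r}e^{-\|\max_i\ell_{\omega_i}\|}\,d\mu(\omega_1)\cdots d\mu(\omega_r).
\end{equation}

It remains to replace the maximum by a sum. If $k\ge1$ of the points $x+b_i-c$ lie in $U$, then $\sum_i\ell_{\omega_i}(c)-\max_i\ell_{\omega_i}(c)$ is at most $(k-1)T\le\binom k2T$. If none of them does, this difference is zero. Since $e^{-t}$ is $1$-Lipschitz for $t\ge0$, it follows that
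\[ e^{-\|\max_i\ell_{\omega_i}\|}\le\prod_{i=1}^re^{-\|\ell_{\omega_i}\|}+T\sum_{i<j}\sum_{c\in P}p(c)\,\mathbf 1_{\{b_i\in c-x+U\}}\mathbf 1_{\{b_j\in c-x+U\}} \]
everywhere on $\Omega^r$. By \eqref{eq:first}, the first term on the right has integral $(\E N_x)^r$. The second has integral
\[ \binom r2T^{r+1}\sum_{c\in P}p(c)\,p(c-x+U)^2\le\binom r2T^{r+1}\delta^2, \]
because $U\subseteq X$. Together with \eqref{eq:rth}, this proves the lemma.
\end{proof}

We can now finish the proof. Vandermonde's identity and Lemmas~\ref{lem:balance} and~\ref{lem:moments} show that, for every $x\in U$,
\begin{align*}
\E\binom{N_x+h-1}{h}&=\sum_{r=1}^h\binom{h-1}{r-1}\E\binom{N_x}{r}\\
&\le\sum_{r=1}^h\binom{h-1}{r-1}\frac{(K+1)^r+\binom r2T^{r+1}\delta^2}{r!}
=\frac{K^h}{h!}+O_h\bigl(K^{h-1}+T^{h+1}\delta^2\bigr).
\end{align*}
Summing over $x\in U$ and applying Lemma~\ref{lem:blocks}, we obtain the required bound for $\E|U+hR_T|$. This establishes Theorem~\ref{thm:random}, and with it Theorem~\ref{thm:main}. \qed

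\section{Proof of Corollary \ref{cor:density}}

We must bound $|(A+B)\cap[1,n]|/n$ from below for every $n\ge1$. Since $1\in A$ and $0\in B$, this ratio is at least $1/n$. If $n<\alpha^{-1/4}$, it therefore exceeds $\alpha^{1/4}$, which is more than enough when $\alpha$ is small.

Suppose that $n\ge\alpha^{-1/4}$, and put $m=\lfloor n/h\rfloor$. Choose a set $A'\subseteq A\cap[1,n-m]$ with exactly $\lceil\alpha(n-m)\rceil$ elements, and let $B'=B\cap[0,m]$. Then $A'+B'\subseteq(A+B)\cap[1,n]$ and $hB'\supseteq[0,m]$. In particular,
\[ |hB'|\ge n/h,\qquad (1-1/h)\alpha n\le|A'|\le\alpha n+1. \]
Let $K=|A'+B'|/|A'|$. By \eqref{eq:plunnecke}, we have $K^h\ge|hB'|/|A'|\ge\alpha^{-1/4}/(2h)$, so $K\to\infty$ as $\alpha\to0$, uniformly in $n$. Theorem~\ref{thm:main} now yields
\[ |A'+B'|^h=K^h|A'|^h\ge(1-o(1))\,h!\,|hB'|\,|A'|^{h-1}\ge(1-o(1))\,\gamma_h^h\,\alpha^{h-1}n^h, \]
and the lower bound follows on taking $h$-th roots.

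For the last assertion, let $g$ be large and take
\[ A=\{1+kg^h:k\in\N_0\},\qquad B=\{ig^j+kg^h: 0\le i<g,\ 0\le j<h,\ k\in\N_0\}. \]
Then $\alpha=g^{-h}$ and $hB=\N_0$. The set $A+B$ meets at most $hg$ residue classes modulo $g^h$, so $\sigma(A+B)\le hg^{1-h}=h\alpha^{1-1/h}$. \qed

\section{Concluding Remarks}

The most immediate remaining question concerns the leading constant of $f_\Z(h,K)$. The loss in Example~\eqref{eq:ex2} has a simple cause: adding $S$ to the subgroup $V^3$ costs nothing, whereas adding $S'$ to an interval makes the interval longer. We suspect that this loss is unavoidable in torsion-free groups, so that
\[ f_\Z(h,K)\sim\Bigl(1-\frac1h\Bigr)^{h-1}\frac{K^h}{h!} \]
for each fixed $h\ge3$. In the first case, $h=3$, Corollary~\ref{cor:tao} places the constant in front of $K^3$ between $2/27$ and $1/6$.

One may also let $h$ grow with $K$. Some restriction is then necessary. If $A$ consists of $n$ linearly independent vectors, then $K=(n+1)/2$ and
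\[ \frac{|hA|}{|A|}=\frac1n\binom{n+h-1}{h}\ge\frac{(2K-1)^{h-1}}{h!}, \]
which is far larger than $K^h/h!$ once $h\ge(1+\varepsilon)\log_2K$. It would be interesting to know whether the bound $(1+o(1))K^h/h!$ persists for $h=o(\log K)$. For fixed $h$, we also do not know whether the relative error in \eqref{eq:main} can be reduced to $O_h(1/K)$.

Finally, the Pl\"unnecke--Ruzsa inequality \cite{Ruzsa89} gives $|kB-lB|\le K^{k+l}|A|$ under the hypothesis of Theorem~\ref{thm:main}. Taking $A$ to be a single point suggests the question of whether
\[ |kB-lB|\le(1+o(1))\frac{K^{k+l}}{k!\,l!}|A|. \]
Our argument does not reach this, since the analogue of Lemma~\ref{lem:spread} would need a bound of order $K^{k+l-1}|X|$ for $|X+(k-1)B-lB|$, and Fact~\ref{fact:petridis} does not supply one.

\end{document}
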